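\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathscr A}
\newcommand{\X}{\mathscr X}
\newcommand{\Hc}{\mathscr H}
\newcommand{\Cz}{\mathscr C}
\newcommand{\Ob}{{\overline\Omega}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ii}{{\mathbf i}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the domains that admit Bogovski\u{\i} and Poincar\'e type operators for the de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

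\begin{abstract}
Costabel and McIntosh proved that on a bounded Lipschitz domain the de Rham complexes of Besov and Triebel--Lizorkin spaces, with or without support conditions, have finite dimensional cohomology represented by the same smooth forms for all values of the indices. We characterize the bounded domains in $\R^n$ for which this conclusion is true, by an isoperimetric inequality for linking numbers. On each such domain there are homotopy operators which gain one derivative in all of these spaces at once.

The inequality holds if all weak tangents of the domain are acyclic, and for $n\le3$ only then. In particular it holds for weakly Lipschitz domains and for quasiballs. In the plane it holds exactly when the boundary consists of finitely many disjoint quasicircles.

\medskip\noindent
\emph{2020 Mathematics Subject Classification.} Primary 58J10, 46E35; Secondary 35B65, 30C65, 42B35.

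\noindent
\emph{Key words and phrases.} Exterior derivative, Bogovski\u{\i} operator, rough domain, linking number, quasicircle, almost diagonal operator.
\end{abstract}

\section{Introduction}

Bogovski\u{\i} \cite{Bo} showed how to invert the divergence on a Lipschitz domain with a gain of one derivative and without leaving the domain. His construction and the averaged Poincar\'e integral were studied for forms of every degree by Mitrea, Mitrea and Monniaux \cite{MMM}, and by Costabel and McIntosh \cite{CM}, who removed all restrictions on the smoothness index.

To state the result of \cite{CM}, let $A^s$, $s\in\R$, be one of the scales $B^s_{pq}$ ($0<p,q\le\infty$) or $F^s_{pq}$ ($0<p<\infty$, $0<q\le\infty$). These include the Sobolev spaces $H^s$. Write $A^s(\Omega)$ for the space of restrictions to $\Omega$, and $A^s_F$ for the elements of $A^s(\R^n)$ supported in a closed set $F$. We say that a bounded domain $\Omega$ is \emph{de Rham regular} if for $0\le\ell\le n$ there are finite dimensional spaces $\Hc_\ell\subset C^\infty(\Ob,\Lambda^\ell)$ and $\widetilde\Hc_\ell\subset C^\infty_\Ob(\Lambda^\ell)$ such that
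\begin{equation}\label{dec}
\begin{aligned}
\{u\in A^s(\Omega,\Lambda^\ell):du=0\}&=dA^{s+1}(\Omega,\Lambda^{\ell-1})\oplus\Hc_\ell,\\
\{u\in A^s_\Ob(\Lambda^\ell):du=0\}&=dA^{s+1}_\Ob(\Lambda^{\ell-1})\oplus\widetilde\Hc_\ell
\end{aligned}
\end{equation}
for all $s,p,q$, and such that the same decompositions hold in $C^\infty(\Ob)$ and $C^\infty_\Ob$. The main theorem of \cite{CM} says that strongly Lipschitz domains are de Rham regular. Its proof covers the domain by finitely many starlike pieces.

Parts of this statement are known on rougher domains. The divergence equation with data in $L^p$ is solvable on John domains \cite{ADM}, and for simply connected plane domains only on those \cite{JKK}. The $L^2$ Hodge theory extends to weakly Lipschitz domains \cite{AM}, but the bi-Lipschitz changes of variables used there do not preserve higher smoothness. Scalar Sobolev functions can be extended from locally uniform domains \cite{Jo,Ro}. The results of arbitrary order for forms, from Hiptmair, Li and Zou \cite{HLZ} to the recent commuting extension operators of Licht \cite{Li}, concern Lipschitz domains. We know of no earlier proof of \eqref{dec} beyond the strongly Lipschitz class.

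In this paper we determine all de Rham regular domains. Let $\Delta$ be the diagonal of $\R^n\times\R^n$, let $\Omega^c=\R^n\setminus\Omega$, and put
\[
W=\Omega^c\times\Ob,\qquad \sigma(x,y)=\dist\bigl((x,y),W\bigr),\qquad t(x,y)=|x-y|.
\]
We say that $\Omega$ satisfies the \emph{linking inequality} if there is a bounded nondecreasing function $\eta\ge0$ on $[0,\infty)$, with $\eta(r)=O(r^N)$ as $r\to0$ for every $N$, such that
\begin{equation}\label{link}
|Z\cdot\Delta|\le\int_{\partial Z}\eta(\sigma/t)\,t^{1-n}+\int_Z\eta(\sigma)
\end{equation}
for every real polyhedral $n$-chain $Z$ in $\R^{2n}$ whose boundary misses $\Delta$. Here $Z\cdot\Delta$ is the intersection number, and the integrals are taken with respect to area, counted with absolute multiplicities. If $\partial Z$ is the product of two cycles in $\R^n$, the left side is the modulus of their linking number. With a large constant in place of $\eta$, \eqref{link} is the familiar area bound for the degree of the Gauss map. The condition therefore says that small cycles close to $\Ob$ can hardly link small cycles close to $\Omega^c$.

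\begin{theorem}\label{main}
For a bounded domain $\Omega\subset\R^n$, $n\ge2$, the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\Omega$ satisfies the linking inequality.
\item[\rm(b)] There are operators $R,T,K,L$ on forms with coefficients in $\mathscr S'(\R^n)$, independent of $s,p,q$, such that
\[
dR+Rd=I-K,\qquad dT+Td=I-L.
\]
The operators $R,T$ lower the degree by one and are bounded from $A^s(\R^n)$ to $A^{s+1}(\R^n)$, and $K,L$ are bounded from $A^s(\R^n)$ to $A^{s'}(\R^n)$ for all $s,s'$. Moreover $R,K$ preserve vanishing in $\Omega$, and $T,L$ preserve support in $\Ob$.
\item[\rm(c)] $\Omega$ is de Rham regular.
\end{itemize}
\end{theorem}

The condition can be verified by blowing up. An open set $V$ is a \emph{weak tangent} of $\Omega$ if there are $a_k\in\partial\Omega$ and $r_k\to0$ such that, with $\Omega_k=(\Omega-a_k)/r_k$, the functions $\dist(\cdot,\Omega_k^c)$ converge locally uniformly to $\dist(\cdot,V^c)$. We call $V$ \emph{acyclic} if it has the real homology of a point; in particular it is then nonempty and connected.

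\begin{theorem}\label{tangent}
If every weak tangent of a bounded domain $\Omega\subset\R^n$ is acyclic, then $\Omega$ is de Rham regular. For $n=2$ and $n=3$ the converse is also true.
\end{theorem}

\begin{corollary}\label{examples}
{\rm(i)} Suppose that each point of $\partial\Omega$ has a neighborhood which is the image of the unit ball under a quasiconformal map $f$, with $f^{-1}(\Omega)$ the upper half ball. Then $\Omega$ is de Rham regular. This covers all bounded weakly Lipschitz domains and all bounded quasiballs.

{\rm(ii)} A bounded plane domain is de Rham regular if and only if its boundary consists of finitely many disjoint quasicircles.
\end{corollary}

Thus \eqref{dec} holds on the two-brick polyhedron and on the Koch snowflake. The hypothesis of Theorem~\ref{tangent} is a local relative of the higher order uniformity of Alestalo \cite{Al} and of Heinonen and Yang \cite{HY}. The description of uniformity by compactness goes back to V\"ais\"al\"a \cite{Va}. We do not decide whether acyclic tangents are necessary when $n\ge4$; there our characterization is \eqref{link}. Also, the operators in (b) are almost diagonal in a wavelet basis, but we do not claim that they have symbols in $S^{-1}_{1,0}$ as those of \cite{CM} do.

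In Section~\ref{S:ops} we obtain a weakly singular kernel from \eqref{link} by duality, and correct its moments without spoiling its support. The main step in the converse, in Section~\ref{S:reg}, is a lemma of Wiener type: a complex which is exact for each smoothness index separately has one contraction that works for all of them.

\section{Notation and definitions}

Throughout, $U=\R^n\setminus\Ob$. We call $\Omega$ \emph{plump} if there is $c>0$ such that, for $a\in\partial\Omega$ and all small $r$ (uniformly in $a$), the ball $B(a,r)$ contains a ball of radius $cr$ in $\Omega$ and another one in $U$. In that case $\Omega^c=\overline U$, $W=\overline{U\times\Omega}$, and $|\partial\Omega|=0$ by the density theorem. A smooth form is \emph{flat} on a set if it vanishes there with all its derivatives. We regard $L^2(\Omega)$ as a subspace of $L^2(\R^n)$.

\subsection{Kernels}

An operator has \emph{degree} $m$ if it maps $\ell$-forms to $(\ell+m)$-forms, and we write $[d,A]=dA-(-1)^mAd$. Its \emph{kernel} is the current $\kappa$ of degree $n+m$ on $\R^{2n}$ for which
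\[
Au(x)=(-1)^{n(\ell+1)}\int_y\kappa(x,y)\wedge u(y).
\]
Then $[d,A]$ has kernel $d\kappa$. We often use the same letter for an operator and its kernel. With $z=x-y$, the identity has kernel $\delta_\Delta=\delta(z)\,dz_1\wedge\dots\wedge dz_n$.

Let $\omega$ be the pull-back by $z/|z|$ of the normalized area form of $S^{n-1}$, so that $d\omega=\delta_\Delta$. Fix $\chi\in C_0^\infty(\R^n)$ equal to $1$ near $0$, and put
\begin{equation}\label{G}
\chi_j=\chi(2^jz),\qquad \Phi_j=\delta_\Delta-d(\chi_j\omega),\qquad G=\chi_0\omega.
\end{equation}
Thus $[d,G]=I-\Phi_0$.

A family $(\kappa_j)$ of smooth forms on $\R^{2n}$ is \emph{regular} if the pull-backs of $\kappa_j$ under $w\mapsto2^{-j}w$ are supported in a fixed strip $t\le C$, and each of their derivatives is bounded uniformly in $j$. It has \emph{$M$ vanishing moments} if, for all large $j$, the coefficients of $\kappa_j$ are orthogonal to the polynomials of degree $<M$, both in $x$ for fixed $y$ and in $y$ for fixed $x$. The \emph{mass} of an $n$-form is its integral over $\R^n\times\{y\}$. For example, $(\Phi_j)$ is a regular family of closed forms of mass $1$.

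\subsection{Almost diagonal operators}

We use the inhomogeneous Lemari\'e--Meyer wavelet basis, normalized on forms by
\[
\psi_\lambda=\psi^e(2^jx-k)\,2^{j|I|}dx_I,\qquad \lambda=(j,k,e,I),\quad j\ge0.
\]
Write $j_\lambda=j$ and $h_\lambda=2^{-j}$, and place $\lambda$ at the point $(2^{-j}k,h_\lambda)$ of the upper half space. Let $\varrho(\lambda,\mu)$ be the hyperbolic distance between these points. Then $|\log(h_\lambda/h_\mu)|\le\varrho(\lambda,\mu)$ and $\sum_\lambda e^{-(n+1)\varrho(\lambda,\mu)}\le C$. The matrices with
\[
\|A\|_N=\sup_\mu\sum_\lambda|A_{\lambda\mu}|\,e^{N\varrho(\lambda,\mu)}<\infty
\]
form a Banach algebra $\A_N$. We put $\A=\bigcap_N\A_N$. An operator is \emph{smoothing} if its entries are $O((h_\lambda h_\mu)^Ne^{-N\varrho(\lambda,\mu)})$ for every $N$. We shall use the following standard facts on wavelets and almost diagonal matrices; see \cite{FJ,FJW}.

\begin{itemize}
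\item[(A1)] An element of $\A$ of degree $m$ acts on $\mathscr S$ and $\mathscr S'$, and is bounded from $A^s(\R^n)$ to $A^{s-m}(\R^n)$ for all $s,p,q$. The algebra $\A$ is closed under transposition and contains $d$ and $G$. Elements of $\A_{3n}$ of degree $\le0$ are bounded on $L^2$. The $\ell$-forms whose coefficient sequence lies in the weighted space $\ell^1(h^s)$ make up $B^{n-s-\ell}_{1,1}(\R^n,\Lambda^\ell)$.

\item[(A2)] The smoothing operators form an ideal in $\A$. They map $A^s$ to every $A^{s'}$, and their kernels are smooth with bounded derivatives. Schwartz kernels are smoothing, as is each member of a regular family. An element of $\A$ of degree $-1$ has a locally integrable kernel $\tau$, smooth off $\Delta$, with
\begin{equation}\label{symb}
|\partial^\gamma\tau|\le C_\gamma\,t^{1-n-|\gamma|}\qquad\text{for all }\gamma.
\end{equation}

\item[(A3)] For every $N$ there is $M$ such that each regular family $(\kappa_j)_{j\ge0}$ with $M$ vanishing moments satisfies
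\[
\sup_j\|\mathrm w_j\kappa_j\mathrm w_j\|_N<\infty,\qquad \mathrm w_j=\operatorname{diag}\bigl(2^{|j-j_\lambda|}\bigr).
\]
In particular $\sum_j\kappa_j\in\A_N$.
\end{itemize}
The estimate in (A3) is the usual one: in each variable, the factor at the coarser scale is expanded by Taylor's formula against the moments of the other factor.

Let $A^{(r)}$ be the matrix with entries $(1-\varrho(\lambda,\mu)/r)_+A_{\lambda\mu}$. If $A\in\A_{N+1}$, then
\begin{equation}\label{trunc}
A^{(r)}\in\A,\qquad\|A-A^{(r)}\|_N\le r^{-1}\|A\|_{N+1}.
\end{equation}
We pass from $\A_N$ to $\A$ by the Mittag-Leffler argument.

\begin{lemma}\label{ML}
Let $\X_N$, $N\ge N_0$, be a decreasing sequence of nonempty sets, with $\X_N$ closed in $\A_N$. If every element of $\X_{N+1}$ is a limit in $\A_N$ of elements of $\X_{N+2}$, then $\bigcap\X_N\ne\emptyset$.
\end{lemma}
\begin{proof}
Choose successively $A_N\in\X_{N+1}$ with $\|A_{N+1}-A_N\|_N\le2^{-N}$. The sequence converges in every $\A_N$.
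\end{proof}

\section{The Bogovski\u{\i} and Poincar\'e type operators}\label{S:ops}

\subsection{Construction of the kernel}

\begin{definition}
A \emph{flat pair} for $\Omega$ consists of an $(n-1)$-form $\tau$, smooth off $\Delta$ and satisfying \eqref{symb}, and a smooth $n$-form $\Theta$ on $\R^{2n}$ with bounded derivatives of all orders, such that $\tau$ is flat on $W\setminus\Delta$, $\Theta$ is flat on $W$, and
\begin{equation}\label{pair}
\delta_\Delta=d\tau+\Theta\qquad\text{as currents.}
\end{equation}
\end{definition}

\begin{proposition}\label{duality}
The linking inequality holds if and only if $\Omega$ has a flat pair. It implies that $\Omega$ is plump.
\end{proposition}
\begin{proof}
For a flat pair, Taylor's formula at the nearest point of $W$ gives $|\tau|\le C_N(\sigma/t)^Nt^{1-n}$ and $|\Theta|\le C_N\sigma^N$ for all $N\ge0$. Integrating \eqref{pair} over $Z$, we get \eqref{link} with $\eta(r)=\inf_NC_Nr^N$.

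Now assume \eqref{link}. Let $Q$ be a cube of side $r$ centered at $a\in\partial\Omega$, and let $m=\max_Q\dist(\cdot,\Omega^c)$. The chain $Q\times\{a\}$ gives $1\le C\eta(Cm/r)+Cr^n$. Hence $m\ge cr$ for small $r$. The chain $\{a\}\times Q$ gives the same bound for $\max_Q\dist(\cdot,\Ob)$. So $\Omega$ is plump.

Let $\phi$ be a test $n$-form on $\R^{2n}$. In a cubical grid of mesh $\epsilon$, form the $n$-chain whose coefficient on each face is the integral of $\phi$ over the dual face. Up to sign, its boundary is obtained in the same way from $d\phi$, and it misses $\Delta$ for almost every translate of the grid. Apply \eqref{link}, average over the translates, and let $\epsilon\to0$. As the weights are locally integrable, we find
\[
\Bigl|\int_\Delta\phi\Bigr|\le C\int_{\R^{2n}}\bigl(|d\phi|\,\eta(\sigma/t)\,t^{1-n}+|\phi|\,\eta(\sigma)\bigr).
\]
By the Hahn--Banach theorem there are measurable forms $\tau_0,\Theta_0$ with
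\[
\delta_\Delta=d\tau_0+\Theta_0,\qquad|\tau_0|\le C\eta(\sigma/t)\,t^{1-n},\qquad|\Theta_0|\le C\eta(\sigma).
\]

We smooth them by de Rham's method on $O=\R^{2n}\setminus W$. Take a regularized distance $\tilde\sigma$ on $O$ with
\[
c\sigma\le\tilde\sigma\le\sigma/10,\qquad|\nabla\tilde\sigma|\le1/10,\qquad|\partial^\gamma\tilde\sigma|\le C_\gamma\sigma^{1-|\gamma|}.
\]
For $|v|\le1$ the map $F_v(w)=w+\tilde\sigma(w)v$ is a diffeomorphism of $O$. Put $\mathscr R\alpha=\int F_v^*\alpha\,\varphi(v)\,dv$, where $\varphi$ is a test function of integral $1$ in the unit ball. Then $\mathscr R$ commutes with $d$, and $|\partial^\gamma\mathscr R\alpha(w)|$ is at most $C_\gamma\sigma^{-|\gamma|}$ times the mean of $|\alpha|$ over $B(w,\sigma/10)$.

Let $f=z/\tilde\sigma:O\to\R^n$. The submanifold $F_v^{-1}(\Delta)$ is a level set of $f$. Therefore $\mathscr R\delta_\Delta=f^*\varphi_1$, where $\varphi_1$ is a test $n$-form on $\R^n$ of integral $1$. Write $\delta_0-\varphi_1=dg$ on $\R^n$, where $g$ has compact support and differs from $\omega$ by a smooth form. Since $f^*\delta_0=\delta_\Delta$, the forms
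\[
\tau=f^*g+\mathscr R\tau_0,\qquad\Theta=\mathscr R\Theta_0
\]
satisfy \eqref{pair} on $O$.

The form $f^*g$ is supported where $t\le C\sigma$, and satisfies \eqref{symb}. Furthermore $|\partial^\gamma\Theta|\le C_\gamma\eta(2\sigma)\sigma^{-|\gamma|}$, and
\[
|\partial^\gamma\mathscr R\tau_0|\le
\begin{cases}C_\gamma\,\eta(2\sigma/t)\,t^{1-n}\sigma^{-|\gamma|}&\text{if }\sigma\le t,\\ C_\gamma\,\sigma^{1-n-|\gamma|}&\text{if }\sigma>t.\end{cases}
\]
Extended by zero, $\tau$ and $\Theta$ thus have the required smoothness, bounds and flatness, and \eqref{pair} holds outside $W\cap\Delta=\{(a,a):a\in\partial\Omega\}$.

Finally, take a cut-off function $\zeta$ equal to $1$ near $W\cap\Delta$, supported within distance $\epsilon$ of this set, with $|d\zeta|\le C/\epsilon$. The current $\delta_\Delta-d\tau-\Theta$ has the same value on $\phi$ and on $\zeta\phi$. This value is at most
\[
C\,\bigl|\{y:\dist(y,\partial\Omega)<\epsilon\}\bigr|\,\Bigl(1+\epsilon^{-1}\int_{|z|<2\epsilon}|z|^{1-n}dz\Bigr),
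\]
which tends to $0$ because $|\partial\Omega|=0$.
\end{proof}

\subsection{Support properties}

In this subsection $\Omega$ is plump.

\begin{lemma}\label{support}
If the kernel of $A\in\A$ vanishes on $U\times\Omega$, then $A$ preserves support in $\Ob$, and its transpose $A'$ preserves vanishing in $\Omega$.
\end{lemma}
\begin{proof}
For $\phi\in C_0^\infty(U)$ the smooth form $A'\phi$ is flat on $\Ob$. It is therefore annihilated by all distributions supported in $\Ob$ \cite[Theorem 2.3.3]{Ho}. For $\phi\in C_0^\infty(\Omega)$ the form $A\phi$ has compact support and is flat on $\overline U=\Omega^c$, and the same argument applies.
\end{proof}

\begin{lemma}\label{moments}
Given $M$ and a regular family $(\kappa_j)$, there is a regular family $(\kappa_j^\circ)$ with $M$ vanishing moments such that $\kappa_j^\circ=\kappa_j$ on $U\times\Omega$.
\end{lemma}
\begin{proof}
For small $j$ take $\kappa_j^\circ=\kappa_j$. For large $j$, use a partition of unity in $y$ at scale $2^{-j}$ to split $\kappa_j$ into pieces, each supported in $B\times B$ for a ball $B$ of radius $C2^{-j}$. Discard the pieces that vanish on $U\times\Omega$. For the others $B$ meets $\partial\Omega$, so $2B$ contains balls $B^+\subset\Omega$ and $B^-\subset U$ of radius $c2^{-j}$.

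Let $\theta^\pm\ge0$ be rescaled copies of a fixed bump function, supported in $B^\pm$. For a function $f$, let $Q^\pm f$ be the product of $\theta^\pm$ with the polynomial of degree $<M$ for which $f-Q^\pm f$ is orthogonal to all polynomials of degree $<M$. Apply $(I-Q_x^+)(I-Q_y^-)$ to the coefficients of the piece. This kills the moments in both variables, and changes the piece only where $x\in\Omega$ or $y\in U$. After rescaling all bounds are uniform, and the modified pieces have bounded overlap. Let $\kappa_j^\circ$ be their sum.
\end{proof}

The next proof uses Coifman's way of inverting an approximate reproducing formula, as presented in \cite{DJS}.

\begin{proposition}\label{proj}
There is $\Pi\in\A$ of degree $0$ which projects $\mathscr S'$ onto the distributions supported in $\Ob$.
\end{proposition}
\begin{proof}
For $N\ge3n$ let $\X_N$ be the set of elements of $\A_N$ of degree $0$ which project $L^2(\R^n)$ onto $L^2(\Omega)$. We first show that $\X_N\ne\emptyset$.

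Take $M\ge1$ as in (A3). Let $P_j$ be convolution with $2^{jn}\phi(2^j\cdot)$, where $\phi\in C_0^\infty$ is chosen so that $P_j$ reproduces polynomials of degree $<M$. Put
\[
S_j=P_j-P_j^\circ,\qquad E_0=S_0,\qquad E_j=S_j-S_{j-1}\quad(j\ge1).
\]
The $S_j$ preserve $L^2(\Omega)$. They are uniformly bounded on $L^2$ and tend strongly to $I$, since $P_j^\circ f\to0$ for test functions $f$. The family $(E_j)$ is regular with $M$ vanishing moments. As $\|\mathrm w_j^{-1}\mathrm w_k^{-1}\|_N\le2^{-|j-k|}$, (A3) gives $\|E_jE_k\mathrm w_k\|_N\le C2^{-|j-k|}$. Summing column by column, we see that
\[
E=\sum_{|j-k|>\nu}E_jE_k\qquad\text{satisfies}\qquad\|E\|_N\le C2^{-\nu}.
\]
Fix $\nu$ so that $\|E\|_N\le\frac12$. From $S_j^2\to I$ we get $\sum_{|j-k|\le\nu}E_jE_k=I-E$. Define
\[
\Pi=(I-E)^{-1}\sum_{|j-k|\le\nu}E_j1_\Omega E_k.
\]
For fixed $k-j$ the operators $E_j1_\Omega E_k$ form a regular family with $M$ vanishing moments, so $\Pi\in\A_N$. All these series converge weakly on $L^2$. Hence $E$ and $(I-E)^{-1}$ preserve $L^2(\Omega)$, and $\Pi$ maps $L^2(\R^n)$ into $L^2(\Omega)$. On $L^2(\Omega)$ the factor $1_\Omega$ can be omitted, so $\Pi=I$ there. Thus $\Pi\in\X_N$.

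If $\Pi\in\X_{N+1}$ and $\Pi_1\in\X_{N+2}$, then $\Pi_1+\Pi_1\Pi^{(r)}(I-\Pi_1)$ lies in $\X_{N+2}$. By \eqref{trunc} it tends in $\A_N$ to $\Pi_1+\Pi_1\Pi(I-\Pi_1)=\Pi$. Lemma~\ref{ML} now gives $\Pi\in\bigcap\X_N$.

By density, $\Pi$ maps $\mathscr S'$ to distributions supported in $\Ob$. For $\phi\in\mathscr S$ the form $(I-\Pi)'\phi$ vanishes in $\Omega$, so it is flat on $\Ob$. Hence $I-\Pi$ annihilates the distributions supported in $\Ob$.
\end{proof}

\begin{remark}
The transpose $\Pi'$ is an extension operator from $A^s(\Omega)$ to $A^s(\R^n)$, for all $s,p,q$ at once, on every plump domain. For Lipschitz domains such an operator is due to Rychkov \cite{Ry}. For related results on thick domains see Triebel \cite{Tr}.
\end{remark}

\subsection{Homotopy relations}

\begin{lemma}\label{poincare}
Let $(\kappa_j)$ be a regular family of closed forms, either of positive degree $<n$, or of degree $n$ and mass $0$. Then $\kappa_j=d\alpha_j$ for a regular family $(\alpha_j)$.
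\end{lemma}
\begin{proof}
Rescale to $j=0$ and use the coordinates $(z,y)$. On a ball containing the supports in $z$, let $J$ be the Bogovski\u{\i}-type operator of \cite[Section 3]{CM}. It acts continuously on smooth forms supported in the closed ball, and $dJ+Jd=I-\theta\int$, where $\theta$ is a fixed test $n$-form and the last term occurs only in degree $n$. Let $J$ act in the variable $z$, by $\alpha\wedge dy_I\mapsto J\alpha\wedge dy_I$. Then $J$ anticommutes with $d_y$, and our hypotheses give $\kappa_j=dJ\kappa_j$.
\end{proof}

\begin{theorem}\label{homotopy}
If $\Omega$ satisfies the linking inequality, then statement {\rm(b)} of Theorem~\ref{main} holds, with $R,T\in\A$ and with $K,L$ smoothing.
\end{theorem}
\begin{proof}
By Proposition~\ref{duality}, $\Omega$ is plump and has a flat pair $(\tau,\Theta)$. The closed forms
\[
\Theta_j=\delta_\Delta-d(\chi_j\tau)=\chi_j\Theta-d\chi_j\wedge\tau,\qquad j\ge0,
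\]
are a regular family. The difference $\Phi_j-\Theta_j=d(\chi_j(\tau-\omega))$ has mass $0$. By Lemma~\ref{poincare} it equals $d\alpha_j$ with $(\alpha_j)$ regular. The forms
\[
(\chi_j-\chi_{j+1})(\tau-\omega)-\alpha_j+\alpha_{j+1}
\]
are closed, of degree $n-1$, and again a regular family. So they equal $d\beta_j$ with $(\beta_j)$ regular. Away from $\Delta$ the sum over $j$ is locally finite and telescopes:
\begin{equation}\label{tele}
\chi_0\tau=G+\alpha_0+d\sum_{j\ge0}\beta_j\qquad\text{on }\R^{2n}\setminus\Delta.
\end{equation}

For each $N\ge3n$, Lemma~\ref{moments} and (A3) give an operator $B_N=\sum\beta_j^\circ\in\A_N$ of degree $-2$ whose kernel equals $\sum\beta_j$ on $U\times\Omega$. The difference of two such operators preserves $L^2(\Omega)$. Therefore
\[
B=(I-\Pi)B_N\Pi
\]
does not depend on $N$, and so $B\in\A$. For $\phi\in C_0^\infty(\Omega)$ we have $B\phi=B_N\phi$ in $U$. Thus the kernel of $B$ also equals $\sum\beta_j$ on $U\times\Omega$. Define
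\[
T=G+\alpha_0+[d,B]\in\A,\qquad L=\Theta_0.
\]
Then $[d,T]=I-\Phi_0+(\Phi_0-\Theta_0)=I-L$. By \eqref{tele}, the kernel of $T$ coincides on $U\times\Omega$ with $\chi_0\tau$, which vanishes there. So does $\Theta_0$. Let $R$ and $K$ be the transposes of $T$ and $L$, with the appropriate sign in each degree. The assertions follow from (A1), (A2) and Lemma~\ref{support}.
\end{proof}

\section{Regularity of the de Rham complex}\label{S:reg}

\subsection{Sufficiency of the linking inequality}

We have shown that (a) implies (b) in Theorem~\ref{main}. The step from (b) to (c) follows the argument of \cite{CM}.

The operators $R$ and $K$ act on the spaces of restrictions to $\Omega$, and $K$ commutes with $d$. If $u\in A^s(\Omega)$ is closed, then $u=dRu+Ku$, where $Ku$ is closed and belongs to $C^\infty(\Ob)$. If $w\in C^\infty(\Ob)$ equals $dv$ with $v\in A^{s+1}(\Omega)$, then $w=d(Rw+Kv)$ also has a primitive in $C^\infty(\Ob)$. Hence the inclusion of $C^\infty(\Ob)$ in $A^s(\Omega)$ induces an isomorphism in cohomology.

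On the closed forms in $L^2(\Omega)$ the operator $K$ is compact. The range of $I-K=dR$ therefore has finite codimension, and the cohomology is finite dimensional. Any complement $\Hc_\ell$ of $dC^\infty(\Ob,\Lambda^{\ell-1})$ in the closed forms of $C^\infty(\Ob,\Lambda^\ell)$ now gives the first line of \eqref{dec} for all the spaces. The second line is obtained in the same way from $T$ and $L$.

\subsection{Necessity of the linking inequality}

\begin{lemma}\label{plump}
A de Rham regular domain is plump.
\end{lemma}
\begin{proof}
Write $\Cz^s=B^s_{\infty\infty}$. We claim that for $F=\Ob$ and for $F=\Omega^c$,
\begin{equation}\label{onto}
\Cz^s_F(\Lambda^n)=d\Cz^{s+1}_F(\Lambda^{n-1})+\Cz^{s+1}_F(\Lambda^n).
\end{equation}
For $F=\Ob$ this follows directly from \eqref{dec}. Let $u\in\Cz^s(\R^n,\Lambda^n)$ vanish in $\Omega$, and choose a test form $b$ with $db=\Phi_0u$ on $\Omega$. Then $Gu+b$ is closed in $\Omega$. By \eqref{dec} it equals $df+g$ there, with $f\in\Cz^{s+2}(\R^n)$ and $g\in C_0^\infty(\R^n)$. The forms $v=Gu+b-df-g$ and $u-dv=\Phi_0u-db+dg$ belong to $\Cz^{s+1}$ and vanish in $\Omega$. This proves \eqref{onto}.

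By the open mapping theorem, the decomposition \eqref{onto} can be made with norm bounds. Apply it $n+1$ times, starting from $\delta_a\in\Cz^{-n}_F$ with $a\in F$. We get
\begin{equation}\label{delta}
\delta_a=\sum_{|\gamma|\le n+1}\partial^\gamma v_\gamma,\qquad v_\gamma\in\Cz^1_F,\quad\|v_\gamma\|_{\Cz^1}\le C,
\end{equation}
with $C$ independent of $a$.

Suppose that $2\epsilon\le r\le1$ and that $F\cap B(a,2r)$ contains no ball of radius $\epsilon$. Let $x\in B(a,r)$. On $B(x,2\epsilon)$ the Zygmund function $v_\gamma$ is within $C\epsilon$ of an affine function $p$. Some ball of radius $\epsilon$ in $B(x,2\epsilon)$ lies in the set where $|p|\ge|p(x)|$, and this ball contains a zero of $v_\gamma$. Hence $|v_\gamma(x)|\le C\epsilon$. Testing \eqref{delta} with a bump function at scale $r$ now gives $1\le C\epsilon/r$.

So for every $a\in F$ and $r\le1$, the set $F\cap B(a,2r)$ contains a ball of radius $cr$. With $F=\Omega^c$ this gives the exterior balls, and it shows that $\Omega^c=\overline U$. Consequently $\Omega$ is the interior of $\Ob$, and $F=\Ob$ gives the interior balls.
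\end{proof}

In the next proposition the index set may be enlarged by finitely many indices placed at the point $(0,1)$. Commuting with slowly varying cut-offs is a device familiar from Sj\"ostrand's proof of Wiener's lemma \cite{Sj}. Here we also let the smoothness index vary slowly over the upper half space.

\begin{proposition}\label{wiener}
Let $P,D\in\A$ have degrees $0$ and $1$, with $P^2=P$, $PD=DP=D$ and $D^2=0$. Suppose that the complex $(P\ell^1(h^s),D)$ is exact for every $s\in\R$. Then there is $H\in\A$ of degree $-1$ with $H=PHP$ and $DH+HD=P$.
\end{proposition}
\begin{proof}
\emph{Step 1: from primitives to contractions.} Let $m(\lambda,\mu)$ be either $(h_\lambda/h_\mu)^s$ or $e^{N\varrho(\lambda,\mu)}$. In both cases the norm $\sup_\mu\sum_\lambda|A_{\lambda\mu}|m(\lambda,\mu)$ is submultiplicative. Suppose that each closed $u\in P\ell^1(m(\cdot,\mu))$ has a primitive in that space of norm at most $C\|u\|$, with $C$ independent of $\mu$. We claim that there is $H=PHP$ of finite norm with $DH+HD=P$.

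Define $H$ by descending induction on the degree. If $e_\mu$ is a unit vector of degree $\ell$, then $(P-HD)e_\mu$ is already defined. It lies in the range of $P$, and it is closed by the identity in degree $\ell+1$. Let $He_\mu$ be a primitive with the stated bound. At the end, replace $H$ by $HP$.

\emph{Step 2: almost diagonal approximate contractions.} Fix $N\ge1$, and $\delta>0$ with $\delta\|P\|_{3N}^2\le\frac14$. For each $s$, the open mapping theorem and Step 1 give a contraction $H$ which is bounded on $\ell^1(h^s)$. Its truncation $H^{(r)}$ belongs to $\A$. The entries of $(DH)^{(r)}-DH^{(r)}$ are at most
\[
r^{-1}\sum_\nu\varrho(\lambda,\nu)\,|D_{\lambda\nu}|\,|H_{\nu\mu}|,
\]
and there is a similar bound for $(HD)^{(r)}-H^{(r)}D$. Together with \eqref{trunc} for $P$, this shows that $P-DH^{(r)}-H^{(r)}D$ has norm $O(1/r)$ on $\ell^1(h^s)$.

The norm of an element of $\A$ on $\ell^1(h^s)$ is continuous in $s$. By compactness we obtain finitely many $H_i\in\A$, and a smooth partition of unity $\zeta_i\ge0$ on $[-N,N]$, such that
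\begin{equation}\label{small}
E_i=P-DH_i-H_iD\quad\text{has norm $\le\delta$ on $\ell^1(h^s)$ for }s\in\supp\zeta_i.
\end{equation}

\emph{Step 3: a weight which is locally a power of $h$.} Let $0<\epsilon<1$. Choose a smooth function $\phi$ on $\R$ such that $\phi(r)=r$ for $r\ge\log\epsilon$, $\phi'=-1$ near $-\infty$, $|\phi'|\le1$ and $|\phi''|\le\epsilon$. Then $\phi(r)-|r|$ is bounded. Given an index $\mu_0$ placed at $(x_0,h_0)$, define functions of $(x,h)$ by
\[
u_1=\log h,\qquad u_2=\log(h_0+|x-x_0|),
\]
\[
\Psi=\phi(u_1-u_2)+u_2-\log h_0,\qquad g=\phi'(u_1-u_2).
\]
The hyperbolic distance to $(x_0,h_0)$ is $2\max(u_1,u_2)-u_1-\log h_0+O(1)$. Hence
\begin{equation}\label{equiv}
|\Psi-\varrho(\cdot,\mu_0)|\le C_\epsilon,\qquad\text{uniformly in }\mu_0.
\end{equation}
In the hyperbolic metric $|\nabla u_1|=1$ and $|\nabla u_2|\le e^{u_1-u_2}$. The last quantity is at most $\epsilon$ wherever $g\ne1$. It follows that $|\nabla\Psi-g\nabla u_1|\le2\epsilon$ and $|\nabla g|\le2\epsilon$. Integrating along geodesics, we get, with $\varrho=\varrho(\lambda,\mu)$,
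\begin{equation}\label{slow}
\begin{gathered}
|\Psi(\lambda)-\Psi(\mu)|\le3\varrho,\qquad|g(\lambda)-g(\mu)|\le2\epsilon\varrho,\\
|\Psi(\lambda)-\Psi(\mu)-g(\mu)\log(h_\lambda/h_\mu)|\le\epsilon(2\varrho+\varrho^2).
\end{gathered}
\end{equation}

\emph{Step 4: exactness with this weight.} We work in $\ell^1(e^{N\Psi})$, where the norm of any $A\in\A$ is at most $\|A\|_{3N}$. Let $Z_i$ be the diagonal matrix with entries $\zeta_i(Ng(\mu))$, and put $\widehat H=\sum H_iZ_i$. Then
\[
P-D\widehat H-\widehat HD=\sum E_iZ_i+\sum H_i(DZ_i-Z_iD).
\]
By \eqref{slow}, the second sum has norm $O(\epsilon)$. Also by \eqref{slow},
\[
\bigl|e^{N\Psi(\lambda)-N\Psi(\mu)}-(h_\lambda/h_\mu)^{Ng(\mu)}\bigr|\le CN\epsilon\,e^{(3N+1)\varrho(\lambda,\mu)}.
\]
The norm on a weighted $\ell^1$ space is computed column by column. So \eqref{small} shows that the first sum has norm at most $\delta+O(\epsilon)$. The implied constants do not depend on $\mu_0$.

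We can therefore fix $\epsilon$, independently of $\mu_0$, such that
\[
E=P(P-D\widehat H-\widehat HD)P=P-D(P\widehat HP)-(P\widehat HP)D
\]
has norm at most $\frac12$. This operator commutes with $P$ and $D$. If $u=Pu$ is closed, then so is $u'=(I-E)^{-1}u$, and
\[
u=(P-E)u'=D(P\widehat HPu').
\]
By \eqref{equiv}, the hypothesis of Step 1 holds for $m=e^{N\varrho}$. Thus the set $\X_N$ of all $H\in\A_N$ of degree $-1$ with $H=PHP$ and $DH+HD=P$ is nonempty.

\emph{Step 5: all orders at once.} Let $H\in\X_{N+1}$ and $H'\in\X_{N+2}$. Then $D(H'H)-(H'H)D=H-H'$. With $Y_r=P(H'H)^{(r)}P$, the operators $H'+DY_r-Y_rD$ belong to $\X_{N+2}$, and they tend to $H$ in $\A_N$ by \eqref{trunc}. Lemma~\ref{ML} completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Assume (c). By Lemma~\ref{plump} the projection $\Pi$ of Proposition~\ref{proj} exists. We remove the cohomology by a mapping cone. Adjoin a basis of $\widetilde\Hc_{\ell+1}$ to the indices of degree $\ell$, for $-1\le\ell<n$, and put
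\[
P(u,w)=(\Pi u,w),\qquad D(u,w)=(d\Pi u+w,0).
\]
These operators belong to $\A$, because $\widetilde\Hc_\ell\subset\mathscr S$, and they satisfy the algebraic hypotheses of Proposition~\ref{wiener}. By (A1), exactness of $(P\ell^1(h^s),D)$ is precisely the second line of \eqref{dec} for the spaces $B^{n-s-\ell}_{1,1}$.

Let $H$ be the contraction given by that proposition, and write $H(u,0)=(H_0u,Yu)$. Then $H_0=\Pi H_0\Pi\in\A$. The operator $Y$, which takes its values in the spaces $\widetilde\Hc_\ell$, has a Schwartz kernel. For $u$ supported in $\Ob$ we have $dH_0u+H_0du=u-Yu$. With $G$ from \eqref{G}, such a form $u$ therefore satisfies
\[
[d,GH_0]u=(I-\Phi_0)H_0u-G(dH_0+H_0d)u=H_0u-\Phi_0H_0u-Gu+GYu.
\]
Consequently the operator
\[
T=G+[d,GH_0]+\Phi_0H_0-GY\in\A
\]
agrees with $H_0$ on forms supported in $\Ob$, and so its kernel $\tau$ vanishes on $U\times\Omega$. Moreover
\[
I-[d,T]=\Phi_0-[d,\Phi_0H_0-GY]
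\]
is smoothing, and its kernel $\Theta=\delta_\Delta-d\tau$ vanishes on $U\times\Omega$ as well. Since $W=\overline{U\times\Omega}$, (A2) shows that $(\tau,\Theta)$ is a flat pair. By Proposition~\ref{duality}, (a) holds.
\end{proof}

\begin{remark}
In proving that (c) implies (a), we used \eqref{dec} only for the scales $B^s_{1,1}$ and $B^s_{\infty\infty}$. These two scales therefore control all the others.
\end{remark}

\subsection{Domains with acyclic tangents}

We now prove the first assertion of Theorem~\ref{tangent} by constructing a flat pair. The method is that of acyclic carriers, combined with the collating formula of \v Cech--de Rham theory \cite{BT}. Assume that all weak tangents of $\Omega$ are acyclic.

For $i=(j,k)\in\Z\times\Z^n$ put $\pi_i(y,r)=\pi'(2^jy-k)\,\pi''(2^jr)$, where the test functions $\pi'$ on $\R^n$ and $\pi''$ on $(0,\infty)$ are chosen so that $\sum_i\pi_i=1$. A tuple $\ii=(i_0,\dots,i_m)$, with repetitions allowed, is a \emph{simplex} if the supports of $\pi_{i_0},\dots,\pi_{i_m}$ have a common point $(y,r)$. It is \emph{inner} if such a point can be found with $y\in\Ob$. Its face $\partial_a\ii$ is obtained by omitting $i_a$. Faces of inner simplices are inner. If $i_0=(j,k)$, we call $j$ the \emph{level} and $2^jx-k$ the \emph{normalized coordinate} of $\ii$, and we write $\Omega_\ii$ for $\Omega$ in this coordinate.

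\begin{lemma}\label{carrier}
To the simplices $\ii$ of sufficiently high level with $m\le n$ one can attach test forms $c_\ii$ on $\R^n$, of degree $n-m$, such that:
\begin{itemize}
\item[\rm(i)] $\int c_\ii=1$ if $m=0$, and $dc_\ii=(-1)^{m+1}\sum_a(-1)^ac_{\partial_a\ii}$ if $m\ge1$;
\item[\rm(ii)] in normalized coordinates, only finitely many different forms occur;
\item[\rm(iii)] if $\ii$ is inner, then in normalized coordinates $\dist(\supp c_\ii,\Omega_\ii^c)\ge c>0$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $m$. Let $m\ge1$, and let $u$ be the right side of the equation in (i). It is closed, and has integral $0$ if $m=1$. Only finitely many changes of coordinates occur between a simplex and its faces. So, in normalized coordinates, $u$ belongs to a finite list. If $\ii$ is not inner, we use a fixed compactly supported primitive for each member of the list. If $\ii$ is inner, then by induction
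\begin{equation}\label{margin}
\dist(\supp u,\Omega_\ii^c)\ge c'>0.
\end{equation}

Fix $u$ in the list. Identify an open set $V$ with the function $\min(1,\dist(\cdot,V^c))$. With locally uniform convergence, the open sets then form a compact metrizable space. For inner $\ii$ the set $\overline{\Omega_\ii}$ meets a fixed ball. Hence every limit $V$ of such sets $\Omega_\ii$, as the level tends to infinity, is either $\R^n$ or a translate of a weak tangent. The limits that satisfy \eqref{margin} form a compact family.

Each $V$ in this family is acyclic. By Poincar\'e duality, $u=dv$ for some $v\in C_0^\infty(V)$. The support of $v$ stays at a fixed positive distance from the complement of every open set near $V$. Finitely many such neighborhoods cover the compact family. They therefore contain all inner $\Omega_\ii$ of high level that satisfy \eqref{margin}. Choose $c_\ii$ among the corresponding finitely many forms $v$.

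For $m=0$ the argument is the same. It uses only that each $V$ is nonempty and so carries a test form of integral $1$.
\end{proof}

On $\R^n_x\times\R^n_y\times(0,r_0)$, with $r_0$ small, define
\[
\Xi_m=\sum_\ii\pi_{i_0}\,d\pi_{i_1}\wedge\dots\wedge d\pi_{i_m}\wedge c_\ii(x),\qquad
\Gamma_m=\sum_\ii d\pi_{i_0}\wedge\dots\wedge d\pi_{i_m}\wedge c_\ii(x).
\]
Since $\sum\pi_i=1$ and $\sum d\pi_i=0$, property (i) gives $d\Xi_m=\Gamma_m-\Gamma_{m-1}$, where $\Gamma_{-1}=0$. For a simplex with $m=n+1$, the sum $\sum_a(-1)^ac_{\partial_a\ii}$ is a closed function with compact support, hence zero. The same computation then gives $\Gamma_n=0$. So $\Xi=\sum_{m=0}^n\Xi_m$ is a closed $n$-form. By (iii), it vanishes near every point $(x,y,r)$ with $(x,y)\in W$.

Write $\Xi=\xi_r+dr\wedge\theta_r$, so that $d\xi_r=0$ and $\partial_r\xi_r=d\theta_r$. For $j\ge j_0$, with $j_0$ large, put
\[
\Theta_j=\xi_{2^{-j}},\qquad\tau_j=-\int_{2^{-j-1}}^{2^{-j}}\theta_r\,dr.
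\]
By (ii) these are regular families. They are flat on $W$, we have $d\tau_j=\Theta_{j+1}-\Theta_j$, and $\Theta_j$ has mass $1$. By Lemma~\ref{poincare}, $\Theta_j-\Phi_j=d\alpha_j$ with $(\alpha_j)$ regular of degree $n-1$. Such forms tend to $0$ in $L^1_{\rm loc}$, so $\Theta_j\to\delta_\Delta$. The series $\tau=\sum_{j\ge j_0}\tau_j$ converges in $L^1_{\rm loc}$ and satisfies \eqref{symb}. Therefore $(\tau,\Theta_{j_0})$ is a flat pair, and $\Omega$ is de Rham regular by Proposition~\ref{duality} and Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{examples}(i)]
Consider a weak tangent given by $a_k$ and $r_k$. Passing to a subsequence, we have $a_k=f(b_k)$ for a single chart $f$, with $b_k$ in a compact part of the equatorial disc. Choose $\epsilon_k$ with $|f(b_k+\epsilon_ke_1)-a_k|=r_k$, and put $f_k(x)=(f(b_k+\epsilon_kx)-a_k)/r_k$. Quasiconformal maps are locally quasisymmetric, so the normalized maps $f_k$ are uniformly quasisymmetric on balls that exhaust $\R^n$. A subsequence converges locally uniformly, together with the inverses, to a homeomorphism of $\R^n$; see \cite[Chapters 10 and 11]{He}. The tangent is the image of a half space under this homeomorphism, and is thus acyclic.
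\end{proof}

\subsection{Domains in dimensions two and three}

We complete the proof of Theorem~\ref{tangent}. Let $\Omega$ be de Rham regular, with a flat pair $(\tau,\Theta)$. Let $V$ be a weak tangent, and let $V'$ be the interior of $V^c$. Plumpness shows that $V$ and $V'$ are nonempty and unbounded, and that $V^c=\overline{V'}$.

Pull $\tau$ and $\Theta$ back by the dilations that define $V$. The estimates \eqref{symb} are invariant, and the pull-backs of $\Theta$ tend to $0$. A subsequence of the pull-backs of $\tau$ therefore converges to a form $\tau_\infty$ which satisfies \eqref{symb}, is flat on $(V^c\times\overline V)\setminus\Delta$, and has $d\tau_\infty=\delta_\Delta$. The current $\tau_\infty-\omega$ is closed on $\R^{2n}$, hence exact. So $\tau_\infty$ and $\omega$ have the same periods on $\R^{2n}\setminus\Delta$.

Suppose that $a$ and $b$ lie in different components of $V$. Let $\alpha$ be the difference of the restrictions of $\tau_\infty$ to $\R^n\times\{a\}$ and $\R^n\times\{b\}$. It is flat on $V^c$, and $\alpha=O(|x|^{-n})$ at infinity by \eqref{symb}. Multiply $\alpha$ by the indicator function of the component containing $a$. The product is smooth and closed on $\R^n\setminus\{a\}$. Its integral over small spheres around $a$ is $1$, while its integral over large spheres tends to $0$. This is impossible, so $V$ is connected. Exchanging the two variables, we see that $V'$ is connected too.

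Hence $S^n\setminus V=\overline{V'}\cup\{\infty\}$ is connected, and $H_{n-1}(V)=0$ by Alexander duality. This settles the case $n=2$.

For $n=3$ it remains to show that each smooth simple closed curve $\gamma\subset V$ bounds in $V$. The form $\alpha(x)=\int_{y\in\gamma}\tau_\infty$ is a closed $1$-form on $\R^3\setminus\gamma$. Up to a common sign, its periods are the linking numbers with $\gamma$. It vanishes on $V'$ and is $O(|x|^{-2})$ at infinity. So $\alpha=d\vartheta$ for a continuous map $\vartheta:S^3\setminus\gamma\to\R/\Z$, which represents a generator of $H^1(S^3\setminus\gamma)$. This map is constant on the connected set $V'$, and therefore on $S^3\setminus V$. The generator thus restricts to zero in $\check H^1(S^3\setminus V)$. By the naturality of Alexander duality, $\gamma$ is zero in $H_1(V)$. Theorem~\ref{tangent} is proved.

\begin{proof}[Proof of Corollary~\ref{examples}(ii)]
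A domain bounded by finitely many disjoint quasicircles satisfies the hypothesis of part (i).

Conversely, let $\Omega\subset\R^2$ be de Rham regular. Choose points $a_i$ in different bounded components of $\Omega^c$. The forms $d\arg(x-a_i)$ belong to $H^{-2}(\Omega)$, are closed in $\Omega$, and are linearly independent modulo exact forms. So $\Omega$ is finitely connected.

All weak tangents are connected. By compactness, and since $\Omega$ is connected, for each $A$ there is $A'$ with the following property: two points at distance at least $r$ from $\Omega^c$ and at most $Ar$ from each other can be joined by a curve of length at most $A'r$ which stays at distance $r/A'$ from $\Omega^c$. This is the Harnack chain condition. Together with the interior balls, it makes $\Omega$ a uniform domain \cite{AHMNT}. Every boundary component of a uniform plane domain is a point or a quasicircle \cite{MS}. A point component would here be an isolated point of $\Omega^c$, which plumpness excludes.
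\end{proof}

\end{document}
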